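# Compactness of Lorentzian conformal groups beyond the simply connected case

Claude

*Autonomous unpublished manuscript*

**Abstract.** Melnick and Pecastaing proved that a closed real-analytic Lorentzian manifold with finite fundamental group has compact conformal group. We obtain the same conclusion under either of two much weaker hypotheses. The first is that some closed timelike curve is null-homotopic. The second is that finite-index subgroups of the fundamental group have only bounded representations in $O(2,n)$. We also prove that, for smooth metrics with no conformally flat open set, the derivatives of any divergent sequence of conformal transformations blow up uniformly on the manifold.

## 1. Introduction

Throughout, $(M,g)$ is a closed connected Lorentzian manifold of dimension $n\ge3$. We write $G=\mathrm{Conf}(M,g)$ and $\Gamma=\pi_1(M)$.

### Known results

Suppose $g$ is real-analytic. D'Ambra [DA] proved that the isometry group is compact if $M$ is simply connected. Zeghib [Z, Part II] extended this to manifolds with no analytic codimension-one foliation. These include the manifolds for which $\Gamma$ has finite index in $SL_d(\mathbb Z)$, $d\ge3$.

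For conformal groups, the best compactness theorem I know is that of Melnick and Pecastaing [MP]: *if $g$ is analytic and $\Gamma$ is finite, then $G$ is compact.*

Later work has concerned the Lorentzian Lichnerowicz conjecture, which says that $G$ preserves a metric in the conformal class unless $g$ is conformally flat. Frances and Melnick [FM] proved it for the identity component of $G$ on analytic 3-manifolds. Dumitrescu, Frances, Melnick, Pecastaing and Zeghib [DFMPZ] proved a local version for conformal vector fields of analytic metrics. The locally homogeneous case is studied in [LMZ].

### New results

**Theorem 1.** *If $g$ is analytic and has a null-homotopic closed timelike curve, then $G$ is compact.*

Every closed Lorentzian manifold has a closed timelike curve. If $\Gamma$ is finite, a multiple of that curve is null-homotopic, so Theorem 1 contains [MP]. But Theorem 1 puts no restriction on the topology. On any $M$, its hypothesis holds for a nonempty $C^0$-open set of analytic metrics: deform the time direction inside a ball until it has a closed orbit, and approximate.

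One cannot replace "timelike" by "causal". On $T^2\times S^3$ take $g=2\,du\,\vartheta+dw^2+g_{S^2}$, where $\vartheta$ is the standard connection form of the Hopf bundle, normalized to have period 1. The Hopf fibres are contractible closed null curves. Yet $(u,w,p)\mapsto(u,w+2u,e^{-4\pi i(u+w)}p)$ is an isometry with unbounded powers.

**Theorem 2.** *If $g$ is analytic and $G$ is noncompact, then some finite-index subgroup of $\Gamma$ has a homomorphism to $O(2,n)$ with unbounded image.*

Hence $G$ is compact for every analytic metric on $M$ in each of the following cases.

* $\Gamma$ has no infinite linear quotient. Examples are finite groups and Higman's group.
* $\Gamma$ is a lattice in $SL_3(\mathbb R)$, or in a connected simple linear Lie group of real rank at least 3. This follows from Margulis superrigidity [Ma], since the corresponding Lie algebras do not embed in $\mathfrak{so}(2,n)$.

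The main dynamical ingredient does not need analyticity. We write $f_k\to\infty$ if $f_k$ leaves every compact subset of $G$.

**Theorem 3.** *Let $g$ be $C^\infty$, with no nonempty conformally flat open set. If $f_k\to\infty$ in $G$, then $\min_{x\in M}\|D_xf_k\|\to\infty$. If $G$ is noncompact, then $M$ carries a continuous field of null lines. In particular, $G$ is compact for every such metric on $S^{4r+1}$, $r\ge1$.*

I do not remove analyticity from [MP] in general, and I do not prove the Lichnerowicz conjecture.

### Sources of ideas

The proofs do not use the theorem of [MP], but they use several known ideas.

* Holonomy sequences and their propagation are due to Frances and Frances–Melnick [F, FM].
* Approximately stable null hypersurfaces, and their use with Haefliger's theorem, are due to Zeghib [Z], following D'Ambra and Gromov.
* Reading a null line field off the Weyl tensor comes from [MP].
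* Deducing isotropy from recurrence goes back to Gromov and Frances; see [FM, §3].

## 2. Preliminaries

Norms on $M$ refer to an auxiliary Riemannian metric, taken analytic if $g$ is. For a conformal map $f$, define $\lambda_f>0$ by $f^*g=\lambda_f^2g$.

### The model

Give $\mathbb R^{2,n}$ coordinates $\mathbf z=(z_1,z_2,z_0,z_{-2},z_{-1})$, with $z_0\in\mathbb R^{n-2}$, and the form $2z_1z_{-1}+2z_2z_{-2}+|z_0|^2$. Let $\mathrm{Ein}$ be the projectivized null cone. Let $H=PO(2,n)$, and let $P$ be the stabilizer of $o=[e_1]$.

The Euclidean norm induces a *round* Riemannian metric on $\mathrm{Ein}$, preserved by a transitive maximal compact subgroup $K<H$. Every element of $H$ has the form $l'a(s,t)l$, with $l,l'\in K$ and
$$a(s,t)=\mathrm{diag}(e^s,e^t,1,e^{-t},e^{-s}),\qquad s\ge t\ge0 .$$

Identify $\{z_1\ne0\}$ with Minkowski space by $\xi\mapsto[1:\xi:-q(\xi)/2]$, where $\xi=(u,w,v)$ and $q=2uv+|w|^2$. Then $P$ contains the linear maps
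$$d(\sigma,\lambda):(u,w,v)\mapsto(\sigma u,\ \lambda w,\ \lambda^2\sigma^{-1}v).$$
In this chart $a(s,t)=d(e^{t-s},e^{-s})$. In the analogous charts $\{z_{\pm2}\neq0\}$, it acts as $d(e^{s\mp t},e^{\mp t})$.

### Developments and holonomy

Let $\pi:\hat M\to M$ be the canonical principal $P$-bundle, with its normal Cartan connection $\omega$ [CS]. The group $G$ acts properly on $\hat M$ and preserves $\omega$.

A path $\hat c$ in $\hat M$ has a *development* $h$ in $H$, defined by $h(0)=1$ and $h^{-1}\dot h=\omega(\dot{\hat c})$. The path $z=h\cdot o$ in $\mathrm{Ein}$ depends only on $c=\pi\hat c$ and $\hat c(0)$. It comes with isomorphisms $T_{c(\tau)}M\to T_{z(\tau)}\mathrm{Ein}$ taking $\dot c$ to $\dot z$. Null geodesics develop into projective lines. Every sufficiently short path from $1\in H$ is a development, uniformly for $\hat c(0)$ in a compact set.

Let $f\hat x=\hat yp$ with $f\in G$ and $p\in P$. Let $\hat c,\hat c'$ start at $\hat x,\hat y$, with developments $h,h'$. If $p(\tau)=h'(\tau)^{-1}p\,h(\tau)$ lies in $P$ for all $\tau$, then
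$$f\hat c(\tau)=\hat c'(\tau)\,p(\tau),\tag{1}$$
because both sides have the same initial point and development.

Let $\exp_{\hat x}\xi$ be the endpoint of the path from $\hat x$ that develops to the translations by $\tau\xi$, $0\le\tau\le1$. For a linear element $p=d$, formula (1) gives
$$f\exp_{\hat x}(\xi)=\exp_{\hat y}(d\xi)\,d.\tag{2}$$

We call $(p_k)$ a *holonomy sequence* of $(f_k)$ at $x$ if, along a subsequence, $f_k\hat x_k=\hat y_kp_k$ with $\hat x_k\to\hat x\in\pi^{-1}(x)$ and $\hat y_k\to\hat y$. One may multiply $(p_k)$ on either side by convergent sequences in $P$. If $f_k\to\infty$, then $p_k\to\infty$. We pass to subsequences freely.

### Curvature

Let $W$ be the Weyl tensor and put $m=2$ if $n\ge4$. Let $W$ be the Cotton tensor and put $m=3$ if $n=3$. Its vanishing on an open set is equivalent to conformal flatness there.

We view $W$ as an equivariant map $\hat M\to\mathbb W=\bigoplus_{|j|\le2}\mathbb W_j$. Here $d(\sigma,\lambda)^{-1}$ acts on $\mathbb W_j$ by the scalar
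$$\lambda^m(\sigma/\lambda)^j.\tag{3}$$

A tensor is *aligned* with a null line $\ell$ if it lies in $\mathbb W_{\ge0}$ in the frames where $\partial_v$ spans $\ell$. It is *strictly aligned* if it lies in $\mathbb W_{>0}$ in these frames. Two distinct null lines are spanned by $\partial_v$ and $\partial_u$ in some frame. Therefore:

$(*)$ *A nonzero tensor strictly aligned with $\ell$ is aligned with no other null line.*

## 3. Proof of Theorem 3

In this section $g$ is only assumed smooth. For an analytic flow with a fixed point, the essential case of the next lemma is the "balanced" case of [DFMPZ].

**Lemma 3.1.** *Suppose $d_k=d(\sigma_k,\lambda_k)$ is a holonomy sequence of $(f_k)\subset G$ at $x$, with $\lambda_k\to0$, $\lambda_k\le\sigma_k$ and $\sigma_k$ bounded. Then $W=0$ near $x$.*

*Proof.* By (2), $(d_k)$ is a holonomy sequence at every point near $x$. So it suffices to show that $W(x)=0$.

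We have $W(\hat x_k)=d_k^{-1}W(\hat y_k)$. The scalars (3) tend to zero unless $m=j=2$ and $\sigma_k\not\to0$. So we may assume $n\ge4$ and, after adjusting frames, $\sigma_k=1$. Fix the subsequence from now on, and suppose $W(x)\neq0$.

Put $\hat y(u)=\exp_{\hat y}(u,0,0)$, and let $W_2(u)$ be the $\mathbb W_2$-component of $W(\hat y(u))$. Then $W_2(0)=W(\hat x)\ne0$. Choose $\varepsilon>0$ so that $W_2(u)$ is defined and nonzero for $|u|\le\varepsilon$. Let $\Sigma$ be the slab $\{|u|<\varepsilon\}$ in Minkowski space.

Consider the conformally invariant quartic form
$$B(Y)=\mathrm{tr}\big[(W(\cdot,Y)Y)^2\big].$$
An element of $\mathbb W_2$ has the form $\sum A_{ij}(du\wedge dw_i)\otimes(du\wedge dw_j)$ with $A$ symmetric. Its quartic form is $\mathrm{tr}(A^2)\,du^4$.

*Step 1.* Let $c:[0,T]\to M$ be a piecewise smooth path from $x$ whose development $z$, based at $\hat x$, lies in $\Sigma$. Lift it to the path $\hat c$ that develops to the translations by $z(\tau)$.

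The paths from $\hat x_k$ with the same development converge to $\hat c$. The paths from $\hat y_k$ that develop to the translations by $d_kz(\tau)$ converge to $\hat y(u(z(\tau)))$. By (1), $(d_k)$ is a holonomy sequence at $c(T)$, with limit frames $\hat c(T)$ and $\hat y(u_T)$, where $u_T=u(z(T))$. This has two consequences.

1. By (2), $f_k$ converges uniformly near $c(T)$, and $f_k(c(T))\to\pi\hat y(u_T)$.
2. We have $W(\hat c(T))=W_2(u_T)$. Since $B$ is bounded on $M$, the covector $du$, transferred to $T_{c(T)}M$, has norm at most a constant $C$ independent of $c$.

*Step 2. If $z(\tau)\in\Sigma$ for $\tau<T$ and $\sup_{\tau<T}|u(z(\tau))|<\varepsilon$, then $z(T)\in\Sigma$.*

Otherwise $\mathbf z=(1,u,w,v,-uv-|w|^2/2)$ tends to infinity as $\tau\to T$. On $\Sigma$ we have $|\mathbf z|\asymp1+|v|+|w|^2$. The gradient of $u$ for the $K$-invariant Lorentzian metric of $\mathrm{Ein}$ is $|\mathbf z|^2\partial_v$. Hence, in the round metric,
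$$|du|\asymp|\mathbf z\wedge\partial_v\mathbf z|\asymp1+|w|^2,\qquad |\partial_{w_1}|=O(|\mathbf z|^{-1/2}).$$

Fix $R>0$. Prolong $z|_{[0,\tau]}$ by the segment in $\Sigma$ along which $|w_1|$ increases by $R$. Its round length tends to zero as $\tau\to T$. So it is the development of a prolongation of $c|_{[0,\tau]}$, and the identification of tangent spaces at its endpoint converges to the one at $c(T)$.

Step 1 now gives $C\ge c_0R^2$, where $c_0>0$ is independent of $R$. This is absurd.

*Step 3.* Let $\gamma:[0,\infty)\to M$ be the null geodesic from $x$ in the direction $\partial_v$, parametrized by Riemannian arclength. By Step 2, it develops into the $v$-axis of $\Sigma$. By Steps 1 and 2, any initial segment of $\gamma$, followed by any path of length less than $\varepsilon/C$, also develops into $\Sigma$.

Thus $f_k$ converges locally uniformly on the $\varepsilon/C$-neighbourhood of $\gamma$. In particular it converges uniformly on the compact closure of $\gamma$, and the limit there is the constant $\pi\hat y$.

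So arbitrarily small neighbourhoods of $\pi\hat y$ contain null curves $f_k\gamma$ of infinite length. This is impossible, because a local time coordinate varies along null curves at a rate comparable to arclength. ∎

### Configurations

Let $f_k\to\infty$ have a holonomy sequence $p_k=l_k'a_kl_k$ at $x$, where $a_k=a(s_k,t_k)$ and $l_k,l_k'$ converge in $K$. Put $\zeta_k=l_ko$, and let $\mathbf z_k$ be a convergent sequence of unit representatives. We call $(a_k,\zeta_k)$ a *configuration* at $x$, and write
$$\zeta=\lim\zeta_k,\qquad\zeta'=\lim a_k\zeta_k .$$
We use four operations on configurations.

**Inversion.** Let $\iota\in K$ exchange $z_j$ and $z_{-j}$. Then $(a_k,\iota a_k\zeta_k)$ is a configuration for $(f_k^{-1})$.

**Linearization.** If $\zeta$ and $\zeta'$ lie in the same chart $\{z_j\ne0\}$, then the linear maps induced by $a_k$ in that chart form a holonomy sequence at $x$.

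To see this, let $n_k,n_k'$ be the translations of the chart taking $[e_j]$ to $\zeta_k$ and $a_k\zeta_k$. They converge, and $a_kn_k=n_k'a_k$. Let $\varpi\in K$ be a coordinate permutation with $\varpi o=[e_j]$. Then
$$p_k=(l_k'n_k'\varpi)(\varpi^{-1}a_k\varpi)(\varpi^{-1}n_k^{-1}l_k),$$
and the outer factors converge in $P$.

**Moving.** Let $\zeta_k(\tau)$ be paths starting at $\zeta_k$. Suppose that these paths and their images under $a_k$ have length at most $\delta$, where $\delta$ is small enough. Then their endpoints form a configuration, with the same $a_k$, at a point within $O(\delta)$ of $x$.

Indeed, choose paths $l_k(\tau),l_k'(\tau)$ in $K$ of length $O(\delta)$, starting at $l_k,l_k'$, with $l_k(\tau)o=\zeta_k(\tau)$ and $l_k'(\tau)a_k\zeta_k(\tau)=o$. Apply (1) with $h=l_k^{-1}l_k(\tau)$ and $h'=l_k'\,l_k'(\tau)^{-1}$.

**Rescaling.** If $t_k\to\infty$ and $|a_k\mathbf z_k|$ is bounded away from zero, then an arbitrarily small move achieves $(z_1,z_2)(\zeta)\neq0$.

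Indeed, suppose $(z_1,z_2)(\mathbf z_k)\to0$. Then $z_0\to0$, because $\mathbf z_k$ is null. The last three components of $a_k\mathbf z_k$ therefore tend to zero, so the pair formed by its first two components stays away from zero. Follow the path of null vectors
$$(\tau^2z_1,\ \tau^2z_2,\ \tau z_0,\ z_{-2},\ z_{-1}),\qquad\tau\ge1,$$
until $\tau^2|(z_1,z_2)|=\delta^2$. This path has length $O(\delta)$. Dividing its image under $a_k$ by $\tau^2$ shows that the length of the image tends to zero.

**Proposition 3.2.** *Suppose $M$ has no conformally flat open set. Then every configuration satisfies*
$$s_k-t_k\to\infty,\qquad\zeta'\ne[e_1],\qquad\zeta\ne[e_{-1}].$$
*Consequently $z_1(\zeta)=0$ and $|a_k\mathbf z_k|=O(e^{t_k})$.*

*Proof.* Suppose $s_k-t_k$ is bounded, so that $t_k\to\infty$. By inversion we may assume $|a_k\mathbf z_k|\ge1$. After rescaling, $z_j(\zeta)\neq0$ for $j=1$ or $j=2$, and then also $z_j(\zeta')\neq0$. Linearization and Lemma 3.1 give a conformally flat open set, a contradiction.

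Next suppose $\zeta'=[e_1]$. Then $\zeta_k$ is a point $\xi_k$ of the Minkowski chart, and both $\|a_k\|$ and $|a_k\xi_k|$ tend to zero in that chart. We make small moves, keeping $\zeta'=[e_1]$, until $z_1(\zeta)\ne0$.

* If $\zeta=[e_{-1}]$, move along $\tau\xi_k$, with $\tau$ decreasing from $1$. In the chart $\{z_{-1}\neq0\}$ this is an outward radial path. Stop at a small fixed radius. The image path has length $O(|a_k\xi_k|)$. Now $\zeta\ne[e_{-1}]$.
* If $\zeta\ne[e_{-1}]$ and $z_1(\zeta)=0$, then $|\xi_k|\to\infty$ and $q(\xi_k)=O(|\xi_k|)$. So $\xi_k=\eta_k+r_k\nu_k$, with $\eta_k$ bounded, $\nu_k$ a unit null vector and $r_k\to\infty$. Move along $\eta_k+r\nu_k$ from $r=r_k$ to a large fixed $r=R$. The homogeneous coordinates are affine in $r$, so this path has round length $O(1/R)$. Its image has length $O(|a_k\xi_k|+|a_k\eta_k|)$, which tends to zero.

Linearization with $j=1$ and Lemma 3.1 again give a contradiction.

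Inversion gives $\zeta\ne[e_{-1}]$. Finally, $\zeta'\neq[e_1]$ implies $e^{s_k}z_1(\mathbf z_k)=O(e^{t_k})$, which gives the last two assertions. ∎

### End of the proof of Theorem 3

Take any sequence $x_k\in M$, and a configuration defined by frames over $x_k$. Since $z_1(\zeta)=0$ and $\zeta\neq[e_{-1}]$, there are unit tangent vectors at $\zeta_k$ whose $z_1$-components stay away from zero. Since $\zeta'\ne[e_1]$, their images under $a_k$ have round norm at least a constant times $e^{s_k}/|a_k\mathbf z_k|$. This tends to infinity. Hence $\|D_{x_k}f_k\|\to\infty$.

Let $\mathcal E=\hat M\times_P\mathrm{Ein}$. Let $\mathcal B\subset\mathcal E$ be the subbundle whose fibre is the light cone of $o$ with $o$ removed. A point of $\mathcal B_x$ determines a null line in $T_xM$, namely the direction of the projective line joining it to $o$.

For $p=l'a(s,t)l$ with $s>t$, let $I(p)=l^{-1}[e_{-1}]$ be the line most contracted by $p$. Fix a reduction of $\hat M$ to $K\cap P$. For $f\hat x=\hat yp$ with $\hat x,\hat y$ in this reduction, put $I_f(x)=[\hat x,I(p)]$.

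By Proposition 3.2, $I_f$ is an everywhere defined continuous section of $\mathcal E$ for all $f$ outside a compact subset of $G$. Moreover, the compact set
$$\mathcal B_0=\{\lim I_{f_k}(x_k):\ f_k\to\infty,\ x_k\in M\}$$
is contained in $\mathcal B$. These limits can be computed from any holonomy sequence, because $\lim I(p_k)$ is the image of the rank-one limit of $p_k^{-1}/\|p_k^{-1}\|$.

For large $f$, the section $I_f$ lies close to $\mathcal B_0$. Projecting it fibrewise to $\mathcal B$ gives a continuous null line field.

On a simply connected manifold, a null line field and a timelike line field give two independent vector fields. These do not exist on $S^{4r+1}$ [SW]. ∎

## 4. Sheets

From now on $g$ is analytic.

The bundle $\mathcal E$ consists of the null lines in the standard tractor bundle, so it carries a connection. The tractor formulas [BEG] describe its restriction to $\mathcal B$ as follows.

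A point of $\mathcal B$ is a pair $[\ell:\theta]$ defined up to a common scalar, where $\ell$ is a nonzero null vector and $\theta\in\mathbb R$. Replacing $g$ by $\Omega^2g$ replaces $\theta$ by $\theta+\ell(\log\Omega)$. A section of $\mathcal B$ is parallel in the direction $Y$ exactly when $Y\perp\ell$ and, for some scalar $\alpha$,
$$\nabla_Y\ell=\theta Y+\alpha\ell,\qquad Y\theta=\alpha\theta-\mathrm{Sch}(Y,\ell).\tag{4}$$
Here $\mathrm{Sch}$ is the Schouten tensor.

The horizontal lifts of the hyperplanes $\ell^\perp$ thus form an analytic distribution $\mathcal D$ of rank $n-1$ on $\mathcal B$. A *sheet* is a connected $(n-1)$-dimensional integral manifold of $\mathcal D$. It projects to an immersed null hypersurface with normal $\ell$, and by (4) it is determined by this hypersurface.

Nagano's theorem [Na] says that the orbits of an analytic distribution are immersed submanifolds, with tangent spaces spanned by iterated brackets. It has three consequences here.

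* The union of all sheets is closed.
* Every sheet lies in a *complete sheet*, one that contains every path tangent to $\mathcal D$ starting on it.
* Through each point of a sheet passes a small disc in its complete sheet, called a *plaque*. It is obtained by exponentiating a local frame of $\mathcal D$, so it depends analytically on the point.

We use the same notions on covers of $M$. A sheet is *bounded* if its image in $\mathcal B$ is relatively compact.

**Lemma 4.1.** *Let $M'$ be a time-oriented cover of $M$. Let $L$ be a bounded complete sheet over $M'$ whose projection lies in a proper closed analytic subset. Then every closed timelike curve meeting this projection is nonzero in $H_1(M';\mathbb R)$.*

*Proof.* We claim that $L\to M'$ is proper. Otherwise, by boundedness, some sequence with no accumulation point in $L$ converges in the ambient bundle. The plaques through its points project to infinitely many distinct analytic graphs over one coordinate disc.

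Almost every vertical segment meets these graphs in infinitely many points of a compact subsegment. So an analytic function vanishing on all the graphs vanishes identically. This contradicts the hypothesis and proves the claim.

The proper immersion $L\to M'$ is co-oriented by the time orientation, so it defines a class in $H^1(M';\mathbb Z)$. A future-directed timelike curve crosses it positively at every intersection point. ∎

Call a null line field, defined on a dense open set, *meromorphic* if near each point of $M$ it is generically spanned by an analytic vector field.

**Lemma 4.2.** *Let $\ell$ be a meromorphic null line field, and let $\mathcal B_1\subset\mathcal B$ be compact. Suppose that, for a dense set of $x\in M$, some point of $\mathcal B_1$ over $x$ lies on a sheet with normal $\ell$. Then $\ell$ extends analytically to $M$, and $\ell^\perp$ is integrable.*

*Proof.* Let $U$ be the dense open set where some local generator of $\ell$ is nonzero. By density and continuity, $\ell$ is geodesic and $\ell^\perp$ is integrable on $U$.

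Define $(n-2)\theta$ to be the trace of $\nabla\ell$ on $\ell^\perp/\ell$. Then $I=[\ell:\theta]$ is a meromorphic section of $\mathcal B$, and it agrees with the given sheets. By density again, $I(U)\subset\mathcal B_1$, and $I$ maps the leaves of $\ell^\perp$ to sheets.

Let $x\in M$. Choose an analytic timelike arc $c$ with $c(0)=x$ and $c(\tau)\in U$ for small $\tau\neq0$. A meromorphic curve in projective space extends analytically. So $I\circ c$ extends to $\tau=0$, with value in $\mathcal B_1$.

The arc $c$ is transverse to null hypersurfaces. By the inverse function theorem, the plaques through the points $I(c(\tau))$ therefore sweep out an analytic section of $\mathcal B$ near $x$. This section agrees with $I$ near $c(\tau)$ for $\tau\ne0$, so it extends $I$. ∎

**Lemma 4.3.** *Let $g_0$ be an analytic metric in the conformal class near $x$. Let $X$ be a Killing field of $g_0$ vanishing at $x$, whose linear part $A$ is a boost or a null rotation. Let $\ell$ be the null line contracted, respectively fixed, by $e^A$.*

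*Then the $g_0$-exponential image $S$ of $\ell^\perp$ is, near $x$, the projection of a sheet with $\theta=0$ relative to $g_0$. The function $g(X,X)$ vanishes on $S$, but not identically.*

*Proof.* In normal coordinates $X$ is the linear field $A$. Write $e^{kA}=l_k'd(\sigma_k,1)l_k$, where $\sigma_k\to\infty$ and $l_k,l_k'$ are Lorentz transformations preserving a small Euclidean ball $D$. We may assume that $l_k'$ converges, and choose coordinates so that $l_k\to1$. Then $\ell=\mathbb R\partial_v$.

Let $T$ be $g_0$ or its Schouten tensor. The identity $(e^{kA})^*T=T$ holds near $0$. By analyticity it holds on the convex set $D\cap e^{-kA}D$. Therefore
$$(l_k^{-1})^*T=d(\sigma_k,1)^*\,l_k'^*T\quad\text{on }D\cap\{u=0\}.$$
In the limit, the restriction of $T$ to $S=\{u=0\}$ is a pullback under $(w,v)\mapsto w$.

For $T=g_0$, this says that $S$ is null, with normal $\partial_v$ and vanishing null second fundamental form. For the Schouten tensor, it gives $\mathrm{Sch}(TS,\partial_v)=0$. These are the equations (4) with $\theta=0$.

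Finally, $A(\ell^\perp)\subset\ell$, so $X$ is proportional to $\partial_v$ on $S$. The quadratic term $q(A\xi)$ of $g_0(X,X)$ at $x$ is not identically zero. ∎

## 5. Proof of Theorem 1

If $g$ is conformally flat, then $\tilde M$ has a conformal immersion into the universal cover $\mathbb R\times S^{n-1}$ of $\mathrm{Ein}$. The first coordinate is strictly monotone along timelike curves, so $\tilde M$ has no closed timelike curve.

We therefore assume that $W\not\equiv0$ and that $G$ is noncompact. We must show that $\tilde M$ has no closed timelike curve. By analyticity, no open set is conformally flat.

### Local symmetries

Let $\mathfrak k$ be the Lie algebra of conformal vector fields on $\tilde M$, and let $\mathfrak k_x$ be the subalgebra of fields vanishing at $x$. Every germ of a conformal vector field extends to $\tilde M$ [Am].

We use Gromov's Frobenius theorem for closed analytic manifolds ([Gr], [Me]; see [FM, §3]). It provides an analytic equivariant map $\kappa$ from $\hat M$ to an algebraic $P$-module, namely a high jet of the curvature, with these properties:

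* $\kappa$ is invariant under local conformal maps.
* The fibres of $\kappa$ are submanifolds, with tangent spaces spanned by the lifts of local conformal vector fields.
* The group of conformal germs fixing $x$ is identified with the stabilizer of $\kappa(\hat x)$ in $P$.

**Lemma 5.1.** *Let a closed noncompact subgroup $G'<G$ preserve a finite measure equivalent to Lebesgue measure. Let $\mathfrak c\subset\mathfrak k$ be a subspace, possibly zero, invariant under all lifts of elements of $G'$. Let $O\subset\tilde M$ be an open set on which $\mathfrak k$ preserves a metric in the conformal class.*

*Then, for almost every $x\in O$, the algebra $\mathfrak k_x$ contains a boost or null rotation $X$ with $[X,\mathfrak c]\subset\mathfrak c$.*

*Proof.* The map $\Phi(\hat x)=(\kappa(\hat x),\omega_{\hat x}(\mathfrak c))$ is well defined on $\hat M$, $G'$-invariant and $P$-equivariant. It takes values in the product of a vector space and a Grassmannian.

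By Poincaré recurrence, for almost every $x$ there are $f_k\to\infty$ in $G'$ with $f_kx\to x$. This gives $p_k\to\infty$ in $P$ with $p_k\Phi(\hat x)\to\Phi(\hat x)$. Orbits of real algebraic groups are locally closed, so the stabilizer of $\Phi(\hat x)$ is noncompact.

This stabilizer is algebraic. By the Jordan decomposition, its Lie algebra contains a nonzero hyperbolic or nilpotent element. On $O$, the algebra $\mathfrak k_x$ lies in $\mathfrak{so}(1,n-1)$, where such elements are boosts or null rotations. ∎

We now distinguish two cases, according to whether $W$ has a nonzero scalar invariant.

### Case I: some homogeneous $O(1,n-1)$-invariant polynomial of positive degree is nonzero on $W$ somewhere

Evaluating the square of this polynomial gives an analytic function $\rho\ge0$, $\rho\not\equiv0$. For some $N>0$, it satisfies $\rho=\lambda_f^N\,(\rho\circ f)$ for every local conformal map $f$.

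The metric $g_0=\rho^{2/N}g$ on $\{\rho>0\}$ is thus invariant under local conformal maps, and it has finite volume. By Lemmas 5.1 and 4.3, almost every $x\in\tilde M$ lies on the projection of a sheet associated with some $X\in\mathfrak k_x$.

**Lemma 5.2.** *In Case I, the complete sheets obtained from Lemma 4.3 with the metric $g_0$ all map into a single compact subset of $\mathcal B$.*

*Proof.* In terms of $g$, the condition $\theta_{g_0}=0$ reads $N\theta\rho+\ell(\rho)=0$. This equation is analytic on $\mathcal B$, so it holds on the whole complete sheet.

Take a point $[\ell:\theta]$ of that sheet with $\rho>0$ and $|\ell|=1$. Such points are dense in the sheet. The $g$-geodesic $\gamma$ with $\dot\gamma(0)=\ell$ is defined on a uniform interval $[-\tau_0,\tau_0]$. Solve
$$\ddot r=-\mathrm{Sch}(\dot\gamma,\dot\gamma)\,r,\qquad r(0)=1,\quad\dot r(0)=\theta.$$
As long as $r>0$, the path $[\dot\gamma:\dot r/r]$ satisfies (4), so it stays in the sheet. Hence $\rho r^N$ is constant along it.

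Since $\rho$ is bounded, $r$ has no zero in $[-\tau_0,\tau_0]$. The coefficient of the differential equation is uniformly bounded, so Sturm comparison bounds $|\theta|$ uniformly. ∎

The set of points of $\tilde M$ lying on closed timelike curves is open. If it were nonempty, it would contain a point $x$ as above. By analytic continuation, the complete sheet through $x$ projects into the proper analytic set $\{g(X,X)=0\}$. Lemmas 5.2 and 4.1 would then give $H_1(\tilde M;\mathbb R)\ne0$, which is absurd. This proves Theorem 1 in Case I.

### Case II: all such polynomials vanish on $W$

**Proposition 5.3.** *In Case II, $M$ has an analytic foliation by null hypersurfaces, invariant under local conformal maps. The tensor $W$ is everywhere strictly aligned with its normal.*

*Proof.* The real Hilbert–Mumford criterion [Bi] says that a real vector on which all invariants of positive degree vanish is contracted to zero by a real split one-parameter subgroup. In $O(1,n-1)$ such a subgroup consists of boosts. So, wherever $W\ne0$, it is strictly aligned with a null line $\ell$. This line is unique by $(*)$.

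*The field $\ell$ is meromorphic.* Strict alignment is an algebraic relation between complex tensors and complex null lines. A real tensor strictly aligned with a nonreal null line is also strictly aligned with the conjugate line. In Lorentzian signature these two lines are not orthogonal, so the argument for $(*)$ shows that the tensor is zero. Thus $\ell$ is unique even among complex null lines.

Read $W$ in an analytic frame over a ball. The complex Zariski closure of its set of values is irreducible. Over a Zariski-dense subset of this variety, the alignment relation has exactly one solution. So, on a nonempty Zariski-open subset, the solution is a rational function of the tensor. Substituting $W$ and clearing denominators shows that $\ell$ is meromorphic.

*Construction of sheets.* Take $f_k\to\infty$ and a small closed ball in $\{W\neq0\}$. Since $\int_M\lambda_{f_k}^n\,d\mathrm{vol}=\mathrm{vol}(M)$, the ball contains points $x_k$ with $\lambda_{f_k}(x_k)$ bounded. For a corresponding configuration, $\lambda_{f_k}(x_k)\asymp|a_k\mathbf z_k|^{-1}$. So $|a_k\mathbf z_k|$ is bounded away from zero.

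* If $t_k\to\infty$, rescale. Proposition 3.2 then gives $z_2(\zeta)\ne0$ and $z_2(\zeta')\ne0$.
* If $t_k$ is bounded, then $(z_2,z_0,z_{-2})(\zeta)$ is a nonzero null vector, by Proposition 3.2. So $z_j(\zeta)\neq0$ for $j=2$ or $j=-2$. Since $|a_k\mathbf z_k|$ is bounded, also $z_j(\zeta')\ne0$.

In both cases, linearization gives a holonomy sequence $d_k=d(\sigma_k,\lambda_k)$ with $\sigma_k\to\infty$ and $\lambda_k$ bounded. It is based at a point $x$ as close to the ball as we wish.

The maps $d_k$ are bounded on $\{u=0\}$. Let $\Theta_k$ be the restriction of $\exp_{\hat x_k}^*\omega$ to a small disc in this hyperplane. By (2), $\mathrm{Ad}(d_k)\Theta_k$ is bounded.

As a diagonal matrix on $\mathbb R^{2,n}$,
$$d_k=\mathrm{diag}(\lambda_k^{-1},\ \sigma_k/\lambda_k,\ 1,\ \lambda_k/\sigma_k,\ \lambda_k).$$
The entry at $e_{-2}$ is negligible compared with each of the others. So $\lim\Theta_k$ takes values in the Lie algebra of the stabilizer of $[e_{-2}]$.

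Consequently $\xi\mapsto[\exp_{\hat x}\xi,\,e_{-2}]$, for small $\xi\in\{u=0\}$, is a parallel section of $\mathcal B$. It is thus a sheet, and its point over $x$ belongs to $\mathcal B_0$.

By (2), $d_kW(\exp_{\hat x_k}\xi)$ is also bounded. By (3), $W$ is then aligned with the normal along the sheet. By $(*)$, this normal is $\ell$. Lemma 4.2 completes the proof. ∎

A closed timelike curve is a closed transversal to this foliation. By Haefliger's theorem [Ha], a closed transversal to an analytic codimension-one foliation is never null-homotopic. This proves Theorem 1. ∎

## 6. Proof of Theorem 2

Suppose that $G$ is noncompact and, for a contradiction, that

**(R)** *every homomorphism from a finite-index subgroup of $\Gamma$ to $O(2,n)$ has bounded image.*

Both assumptions pass to finite covers, so we may take $M$ time-oriented. We record three consequences of (R).

* Every finite cover has $b_1=0$. So homomorphisms from finite-index subgroups of $\Gamma$ to solvable groups have finite image.
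* The same holds for $PGL_2(\mathbb R)\cong SO(1,2)$, whose bounded subgroups are virtually abelian. It therefore holds for extensions of $PGL_2(\mathbb R)$ by solvable groups.
* Property (R) also holds for targets that are quotients of closed subgroups of $O(2,n)$ by finite central subgroups. Indeed, finitely generated linear groups are virtually torsion-free, so such homomorphisms lift on a finite-index subgroup.

Suppose $g$ is conformally flat. Its holonomy group is bounded, so it preserves a Riemannian metric on $\mathrm{Ein}$, and the developing map is a covering. Then $\tilde M\cong\mathbb R\times S^{n-1}$ has two ends, so $\Gamma$ is virtually $\mathbb Z$. This contradicts (R). We are therefore in Case I or Case II of §5.

### 6.1. Null foliations under (R)

**Lemma 6.1.** *Assume (R), and let $\mathcal F$ be an analytic foliation of $M$ by null hypersurfaces. Write $u$ for its local transverse coordinates.*

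*(a) No finite cover carries a nonzero holonomy-invariant meromorphic differential $\beta(u)\,du^j$, where $j$ is a nonzero integer.*

*(b) Let $V$ be a finite-dimensional $\Gamma$-invariant space of analytic sections, over $\tilde M$, of a line bundle on $M$. Only countably many leaves in $\tilde M$ lie in the zero set of some nonzero element of $V$.*

*(c) If $\mathfrak k$ preserves $\mathcal F$, then $\mathfrak k$ is tangent to $\mathcal F$.*

*Proof.* First, no finite cover has a map to $\mathbb{RP}^1$ that is constant on leaves and locally finite-to-one on transversals. Otherwise all its leaves would be compact. A closed timelike curve would have positive intersection number with one of them, giving $b_1>0$.

(a) Near any leaf $u=0$, write $|\beta|^{1/j}=|u|^sb(u)$, with $b$ positive and analytic.

* If $s\notin\mathbb Z$, the form $|u|^sb\,du$ has a unique primitive $F$ equal to $u|u|^s$ times an analytic function.
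* If $s\in\mathbb Z$, take a primitive $F$ of $u^sb\,du$ equal to a meromorphic function plus a multiple of $\log|u|$.

Set $F=\infty$ on $u=0$ if $F$ is unbounded there. These local functions are independent of the analytic coordinate $u$, and agree on overlaps, up to $F\mapsto\pm F+\text{const}$.

Their monodromy is solvable, hence finite. So they define a map on a finite cover of the kind just excluded.

(b) In a foliation box, let $V_u\subset V$ be the subspace vanishing on the local leaf $u$. It is the common kernel of linear forms depending analytically on $u$. Outside a discrete set of values of $u$ it has constant dimension $e$, and it extends to an analytic curve in the Grassmannian. The number $e$ is the same in all boxes. We must show that $e=0$.

Otherwise these curves define an equivariant analytic map $\Psi:\tilde M\to\mathbb P(\Lambda^eV)$, constant on leaves. It is nonconstant, because no nonzero section vanishes on every leaf. Let $\mathbb{RP}^r$ be the span of its image.

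An analytic curve spanning $\mathbb{RP}^r$ has Wilczynski invariants [Wi]. These are meromorphic differentials of degrees $3,\dots,r+1$, invariant under projective transformations and reparametrizations. They all vanish exactly when the curve lies in a rational normal curve.

By (a), they vanish for $\Psi$. So $\Psi$ maps to a rational normal curve $\mathbb{RP}^1$, on which $\Gamma$ acts through $PGL_2(\mathbb R)$. This action has finite image. We again obtain an excluded map on a finite cover.

(c) Let $V$ be the image of $\mathfrak k$ in the sections of $T\tilde M/T\mathcal F$. Its elements are locally of the form $\beta(u)\partial_u$. If $\dim V\ge2$, every leaf lies in the zero set of a nonzero element, contrary to (b). If $\dim V=1$, a finite-index subgroup of $\Gamma$ acts trivially on $V$, contrary to (a) with $j=-1$. ∎

**Lemma 6.2.** *Suppose that, on an open set $O\subset\tilde M$, the algebra $\mathfrak k$ preserves an analytic metric $g_0$ in the conformal class and an analytic null line field $\ell$. Suppose that $\mathfrak k_x$ contains a null rotation for almost every $x\in O$.*

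*Then $\ell^\perp$ is integrable on $O$, and its leaf through any such $x$ is locally the hypersurface $S$ of Lemma 4.3.*

*Proof.* Let $X\in\mathfrak k_x$ be a null rotation with linear part $A$. Its only invariant null line must be $\ell(x)$. Consider the derivative
$$\nabla^0\ell:T_x\tilde M\to\mathrm{Hom}(\ell,\ell^\perp/\ell),$$
taken with respect to $g_0$. It is $A$-equivariant, and $A$ acts trivially on the target. So it vanishes on $\mathrm{im}\,A$.

The field $X$ vanishes along geodesics from $x$ tangent to $\ker A$. By the Killing identity, $\nabla^0X$ is parallel along them, and hence so is $\ell$. So $\nabla^0\ell$ also vanishes on $\ker A$.

Now $\ker A+\mathrm{im}\,A=\ell^\perp$. By continuity, $\ell$ is parallel along $\ell^\perp$ throughout $O$. So $\ell^\perp$ is integrable with totally geodesic leaves. ∎

Under (R), the field $\ell$ of Lemma 6.2 cannot be the normal of an analytic foliation of all of $M$. If it were, uncountably many leaves would lie in zero sets of nonzero functions $g(X,X)$. This would contradict Lemma 6.1(b), applied to $V=\mathrm{span}\{g(Y,Y):Y\in\mathfrak k\}$.

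### 6.2. Case II

Let $\mathcal F$ be the foliation of Proposition 5.3, with normal $\ell$. By Lemma 6.1(c), $\mathfrak k$ is tangent to $\mathcal F$. We verify the hypotheses of Lemma 6.2. By the preceding paragraph, this gives a contradiction.

For a local conformal map $f$, let $\mu_f$ be the norm of its derivative on $TM/T\mathcal F$. With the dual norm on $\ell$, the map $f$ scales $\ell$ by $\lambda_f^2/\mu_f$.

*Step 1. There are an analytic function $\varrho\ge0$, $\varrho\not\equiv0$, and constants $a,b>0$ such that*
$$\varrho=\lambda_f^a\mu_f^b\,(\varrho\circ f)\tag{5}$$
*for every local conformal map $f$.*

Let $j\in\{1,2\}$ be the lowest weight occurring in $W$ in frames adapted to $\ell$. By (3), the squared norm of that component satisfies (5) with $(a,b)=(2m-2j,2j)$. This suffices unless $m=j=2$.

In that case, the quartic form $B$ of Lemma 3.1 is locally $\beta\,du^4$, with $\beta\not\equiv0$. By Lemma 6.1(a), $\beta$ is not constant along all leaves. So the invariant tensor $d\beta|_{T\mathcal F}\otimes du^4$ is not identically zero.

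If its restriction to $\ell$ is not identically zero, the squared norm of that restriction satisfies (5) with $(a,b)=(4,6)$. Otherwise its squared norm on $\ell^\perp/\ell$ satisfies (5) with $(a,b)=(2,8)$.

*Step 2. For each $x$, we have $\sup_{f\in G}\mu_f(x)<\infty$.*

Cover $M$ by finitely many semianalytic foliation boxes $U_i$, with transverse coordinates $u_i$ defined near their closures. The relation
$$\mathcal R=\{(y,y'):\kappa(\hat y')\in P\cdot\kappa(\hat y)\}$$
is semianalytic in $M\times M$, because the orbit relation of $P$ is semialgebraic. By uniform finiteness for relatively compact subanalytic families [BM], the sets $\mathcal R_y\cap U_i$ have at most $N_0$ components, for some constant $N_0$.

Each $\mathcal R_y$ is the projection of a fibre of $\kappa$. Since $\mathfrak k$ is tangent to $\mathcal F$, it lies in countably many leaves. So $u_i$ is constant on each component of $\mathcal R_y\cap U_i$. In particular, $u_i$ takes at most $N_0$ values on $Gy\cap U_i$.

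It follows that there are at most $N_0$ distinct germs at $x$ of the form $u_i\circ f$, with $f\in G$ and $fx\in U_i$. Indeed, $N_0+1$ distinct analytic germs would take distinct values at a generic nearby point. This bounds $\mu_f(x)$.

*Step 3.* By (5) and Step 2, the measurable function $\phi=\inf_{f\in G}\lambda_f\le1$ is positive wherever $\varrho>0$. The chain rule gives $\phi=\lambda_f\,(\phi\circ f)$. So $\phi^n\,\mathrm{vol}$ is a finite $G$-invariant measure equivalent to Lebesgue measure.

On a foliation box where $\varrho>0$, the algebra $\mathfrak k$ preserves $u$. By (5), it therefore preserves the analytic metric
$$g_0=\big(\varrho/|du|^b\big)^{2/a}g .$$
By Lemma 5.1, almost every $\mathfrak k_x$ contains a boost or a null rotation. A boost cannot preserve the nonzero null covector $du$. So the hypotheses of Lemma 6.2 hold, and Case II is impossible.

### 6.3. Case I

Where $\rho>0$, the algebra $\mathfrak k_x$ is an algebraic subalgebra of $\mathfrak{so}(T_x\tilde M)$. Its unipotent radical $\mathfrak u_x$ is the kernel of the trace form on $\mathfrak k_x$. Both spaces are defined by linear equations depending meromorphically on $x$. So their dimensions are constant on a dense open set of full measure, and we work on that set.

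Suppose $\mathfrak u_x\neq0$ there. Its nonzero elements are null rotations about a common null line $\ell(x)$, which is the image of the square of any one of them. By Cramer's rule, $\ell$ is a meromorphic line field on $M$. It is invariant under local conformal maps.

By Lemmas 6.2, 5.2 and 4.2, $\ell$ is the normal of an analytic foliation of $M$. This was excluded at the end of §6.1.

So $\mathfrak k_x$ is reductive, and hence stable under a Cartan involution [Mo]. By Lemma 5.1, it contains a boost or a null rotation for almost every $x$. For such $x$,
$$\mathfrak k_x=\mathfrak{so}(E)\oplus\mathfrak m,\qquad\mathfrak m\subset\mathfrak{so}(E^\perp),$$
where $E\subset T_x\tilde M$ is a Lorentzian subspace of dimension $e\ge2$.

Near $x$, the $\mathfrak k$-orbits form a foliation, so $\mathfrak k_x$ acts trivially on their normal space. Hence $E$ is tangent to the orbit through $x$.

**An ideal attached to $x$.** Choose a boost $X\in\mathfrak{so}(E)$ with eigenvalues $0,\pm1$. The map $Y\mapsto(Y(x),\nabla^0Y(x))$ embeds $\mathfrak k$ equivariantly in $T_x\tilde M\oplus\mathfrak{so}(T_x\tilde M)$. So $\mathrm{ad}X$ is diagonalizable, with eigenspaces $\mathfrak k^{-1},\mathfrak k^0,\mathfrak k^1$. The subspace
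$$\mathfrak h=\mathfrak k^{-1}+[\mathfrak k^{-1},\mathfrak k^1]+\mathfrak k^1$$
is an ideal.

Let $D$ be a derivation of $\mathfrak k$. After subtracting an element of $\mathrm{ad}(\mathfrak k^{-1}+\mathfrak k^1)$, we have $DX\in\mathfrak k^0$. Then $[D,\mathrm{ad}X]=\mathrm{ad}(DX)$ lies in both the kernel and the image of the semisimple operator $[\,\cdot\,,\mathrm{ad}X]$, so it is zero.

It follows that the finite-index subgroup $\mathrm{Aut}(\mathfrak k)^0$ of $\mathrm{Aut}(\mathfrak k)$ preserves both $\mathfrak h$ and the affine space $\mathrm{ad}X+\mathrm{ad}\,\mathfrak h$.

Only finitely many ideals $\mathfrak h$ arise as $x$ varies. Indeed, $\mathrm{ad}X$ is conjugate under $\mathrm{Aut}(\mathfrak k)^0$ into the Lie algebra of a fixed maximal split torus. Only finitely many elements of that algebra have all their eigenvalues in $\{0,\pm1\}$.

Let $\mathcal C\subset\tilde M$ be the nonempty open set of points whose images in $M$ lie on closed timelike curves. Their images in any finite cover also lie on closed timelike curves.

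By Lemmas 5.2 and 4.1, the following is enough to contradict (R). It suffices to find $x\in\mathcal C$ and a hypersurface $S$ through $x$, as in Lemma 4.3, that lies in a proper analytic set invariant under a finite-index subgroup of $\Gamma$. The corresponding finite cover would then have $b_1>0$.

**Suppose $e=2$ for some $x\in\mathcal C$.** Then $\dim\mathfrak k^{\pm1}=1$. So $\mathfrak h$ is $\mathbb R^2$, the three-dimensional Heisenberg algebra, or $\mathfrak{sl}_2(\mathbb R)$. In each case $\mathrm{Aut}(\mathfrak h)$ is an extension of $PGL_2(\mathbb R)$ by a solvable group.

By (R), a finite-index subgroup of $\Gamma$ acts through $\mathrm{Aut}(\mathfrak k)^0$ and acts trivially on $\mathfrak h$. It then acts by translations on $\mathrm{ad}X+\mathrm{ad}\,\mathfrak h$. So a further finite-index subgroup commutes with $\mathrm{ad}X$. This subgroup preserves the analytic set
$$Z=\{y\in\tilde M:\ g_y(Y_0,Y_1)=0\ \text{ for all }Y_0\in\mathfrak k^0,\ Y_1\in\mathfrak k^1\}.$$

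In $g_0$-normal coordinates at $x$, we have $X=u\partial_u-v\partial_v$ and $S=\{u=0\}$. Each function $\varphi=g_0(Y_0,Y_1)$ satisfies $X\varphi=\varphi$. The forward orbits of $X$ in $S$ stay bounded, so $\varphi$ vanishes on $S$. Thus $S\subset Z$.

Choose $Y_1\in\mathfrak k^1$ with $Y_1(x)=\partial_v$. Then $g_0(X,Y_1)$ has differential $du$ at $x$. So $Z$ is proper, as required.

**Suppose $e\ge3$ for almost every $x\in\mathcal C$.** Fix an ideal $\mathfrak h$ that occurs on a subset $\mathcal C'\subset\mathcal C$ of positive measure, and let $x\in\mathcal C'$.

The sum of the nontrivial irreducible $\mathfrak{so}(E)$-submodules of $\mathfrak k$ is isomorphic to $\mathfrak{so}(E)\oplus E$. This sum is an ideal, because $\Lambda^2E$ has no invariant vector. It contains $\mathfrak k^{\pm1}$, and hence $\mathfrak h$. Conversely, $\mathfrak h$ meets the simple algebra $\mathfrak{so}(E)$ nontrivially, so it contains $[\mathfrak{so}(E),\mathfrak k]$. Therefore $\mathfrak h\cong\mathfrak{so}(E)\oplus E$ as a module.

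The local $\mathfrak h$-orbit of $x$ is an $e$-dimensional Lorentzian manifold, on which $\mathfrak h$ acts faithfully by Killing fields. Since $\dim\mathfrak h=e(e+1)/2$, this orbit has constant curvature. So $\mathfrak h$ is one of
$$\mathfrak{so}(1,e),\qquad\mathfrak{so}(2,e-1),\qquad\mathfrak{so}(1,e-1)\ltimes\mathbb R^e .$$
Correspondingly, $\mathrm{Aut}(\mathfrak h)^0$ is $SO^0(1,e)$, $PSO^0(2,e-1)$, or the identity component of the similarity group of $\mathbb R^{1,e-1}$. Each is a quotient of a closed subgroup of $O(2,n)$ by a finite central subgroup.

Pass to a finite cover and a closed noncompact group $G'$ of its conformal transformations, all of whose lifts act through $\mathrm{Aut}(\mathfrak k)^0$. By (R), the closure $C$ of the image of $\Gamma$ in $\mathrm{Aut}(\mathfrak h)$ is compact. Its Lie algebra is $\mathrm{ad}\,\mathfrak c$ for a subalgebra $\mathfrak c\subset\mathfrak h$. Lifts of elements of $G'$ normalize $\Gamma$, so they preserve $\mathfrak c$.

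By Lemma 5.1, for some $x\in\mathcal C'$ there is a boost or null rotation $X'\in\mathfrak k_x$ that normalizes $\mathfrak c$. Since $X'$ has real spectrum, it lies in $\mathfrak{so}(E)\subset\mathfrak h$.

A connected group of automorphisms of the compact group $C^0$ consists of inner automorphisms. So $e^{\tau\,\mathrm{ad}X'}$ is bounded on $\mathfrak c$. Since $\mathrm{ad}X'$ has real spectrum, this forces $[X',\mathfrak c]=0$.

Thus $C^0$, and with it a finite-index subgroup of $\Gamma$, fixes $X'$. The proper analytic set $\{g(X',X')=0\}$ is invariant under that subgroup, and it contains the hypersurface $S$ of Lemma 4.3.

This last contradiction proves Theorem 2. ∎

## References

[Am] A. M. Amores, *Vector fields of a finite type G-structure*, J. Differential Geom. 14 (1979).

[BEG] T. N. Bailey, M. G. Eastwood, A. R. Gover, *Thomas's structure bundle for conformal, projective and related structures*, Rocky Mountain J. Math. 24 (1994).

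[BM] E. Bierstone, P. Milman, *Semianalytic and subanalytic sets*, Publ. Math. IHÉS 67 (1988).

[Bi] D. Birkes, *Orbits of linear algebraic groups*, Ann. of Math. 93 (1971).

[CS] A. Čap, J. Slovák, *Parabolic Geometries I*, Amer. Math. Soc., 2009.

[DA] G. D'Ambra, *Isometry groups of Lorentz manifolds*, Invent. Math. 92 (1988).

[DFMPZ] S. Dumitrescu, C. Frances, K. Melnick, V. Pecastaing, A. Zeghib, *A local Lorentzian Ferrand–Obata theorem for conformal vector fields*, arXiv:2511.03713.

[F] C. Frances, *Dégénérescence locale des transformations conformes pseudo-riemanniennes*, Ann. Inst. Fourier 62 (2012).

[FM] C. Frances, K. Melnick, *The Lorentzian Lichnerowicz conjecture for real-analytic, three-dimensional manifolds*, arXiv:2108.07215.

[Gr] M. Gromov, *Rigid transformations groups*, in Géométrie différentielle (Paris, 1986), Hermann, 1988.

[Ha] A. Haefliger, *Structures feuilletées et cohomologie à valeur dans un faisceau de groupoïdes*, Comment. Math. Helv. 32 (1958).

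[LMZ] T. Leistner, L. Mehidi, A. Zeghib, *Locally conformally homogeneous Lorentzian spaces*, arXiv:2602.02723.

[Ma] G. A. Margulis, *Discrete Subgroups of Semisimple Lie Groups*, Springer, 1991.

[Me] K. Melnick, *A Frobenius theorem for Cartan geometries, with applications*, Enseign. Math. 57 (2011).

[MP] K. Melnick, V. Pecastaing, *The conformal group of a compact simply connected Lorentzian manifold*, J. Amer. Math. Soc. 35 (2022), 81–122.

[Mo] G. D. Mostow, *Self-adjoint groups*, Ann. of Math. 62 (1955).

[Na] T. Nagano, *Linear differential systems with singularities and an application to transitive Lie algebras*, J. Math. Soc. Japan 18 (1966).

[SW] N. Steenrod, J. H. C. Whitehead, *Vector fields on the n-sphere*, Proc. Nat. Acad. Sci. USA 37 (1951).

[Wi] E. J. Wilczynski, *Projective Differential Geometry of Curves and Ruled Surfaces*, Teubner, 1906.

[Z] A. Zeghib, *Isometry groups and geodesic foliations of Lorentz manifolds*, Parts I and II, Geom. Funct. Anal. 9 (1999).
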